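# Diffusions and geodesic metrics on doubling spaces of bounded turning

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complete doubling metric space carries a symmetric diffusion satisfying the elliptic Harnack inequality if and only if it has bounded turning. Any doubling measure can be prescribed as the symmetrizing measure, and the heat kernel satisfies sub-Gaussian estimates in a quasisymmetrically equivalent metric. We also prove that every such space is quasisymmetric to a geodesic space, with an arbitrarily small increase of dimension.

## 1. Introduction

Which metric spaces carry an analogue of Brownian motion? We answer this existence question for complete doubling spaces, taking "analogue of Brownian motion" to mean a strongly local regular Dirichlet form with the elliptic Harnack inequality.

A space $(X,d)$ has *bounded turning* if any two points $x,y$ lie in a continuum of diameter at most $Cd(x,y)$. A metric $\theta$ is *quasisymmetric* to $d$ if $\theta(x,y)/\theta(x,z)\le\eta(d(x,y)/d(x,z))$ for some homeomorphism $\eta$ of $[0,\infty)$. The *elliptic Harnack inequality* (EHI) says that, for fixed $C$ and $\varepsilon$,
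$$\operatorname*{ess\,sup}_{B(x,\varepsilon R)}h\le C\operatorname*{ess\,inf}_{B(x,\varepsilon R)}h$$
whenever $h\ge0$ is harmonic in $B(x,R)$. Completeness, bounded turning, doubling of metrics and measures, and EHI are all quasisymmetric invariants.

### Previous results

Diffusions with EHI exist on doubling spaces with a Poincaré inequality for upper gradients [Ch, St]. On fractals, the known constructions use special structure:

- the gasket and nested fractals [BP, Li];
- symmetric carpets [BB, KZ];
- unconstrained and pillow-type carpets [CQ, CQW];
- Laakso-type spaces [Mu, AES].

Kigami's general construction [Ki] assumes an analytic condition, conductive homogeneity, and low dimension. The characterizations of heat kernel bounds, including Eriksson-Bique's solution of the resistance conjecture [EB], start from a given Dirichlet form.

In the other direction, Barlow, Chen and Murugan [BCM] showed that a doubling space with EHI is connected by quasi-arcs, and so has bounded turning. To my knowledge the converse was not known, even for geodesic spaces.

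Quasisymmetric equivalence to a geodesic space was proved for doubling arcs of bounded turning by Tukia and Väisälä [TV], and for such trees by Bonk and Meyer [BM].

### New results

**Theorem 1.** Let $(X,d)$ be a complete doubling metric space with at least two points. The following are equivalent.

(a) $X$ has bounded turning.

(b) $d$ is quasisymmetric to a geodesic metric.

(c) For some Radon measure of full support, $X$ carries a strongly local regular Dirichlet form satisfying EHI.

(d) For **every** doubling measure $\mu$ there are a strongly local regular Dirichlet form on $L^2(\mu)$ satisfying EHI, a metric $\theta$ quasisymmetric to $d$, and $\beta\ge2$, such that the heat kernel satisfies
$$p_t(x,y)\le \frac{C}{\mu(B_\theta(x,t^{1/\beta}))}\exp\Big(-c\Big(\frac{\theta(x,y)^\beta}{t}\Big)^{1/(\beta-1)}\Big),$$
$$p_t(x,y)\ge \frac{c}{\mu(B_\theta(x,t^{1/\beta}))}\quad\text{if }\theta(x,y)\le ct^{1/\beta}.$$

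We call these two bounds HKE($\beta$).

**Theorem 2.** Let $(X,d)$ be complete, doubling and of bounded turning, and let $0<\alpha<1$. There is a geodesic metric $\rho$ quasisymmetric to $d$, with $\eta(t)=Ct^\alpha$ for $t\le1$. The Hausdorff and Assouad dimensions of $\rho$ are at most $1/\alpha$ times those of $d$.

In particular, the conformal Hausdorff and Assouad dimensions of $X$ can be computed using geodesic metrics only. Both theorems apply to the boundary of every one-ended hyperbolic group, which is doubling and of bounded turning [BK]. No symmetry, self-similarity or dimension bound is assumed. The form we construct is not claimed to be canonical or self-similar.

### Method

To construct uniform domains, Rajala [Ra, Lemma 2.1] chooses radii around the points of a net one at a time, so that the numbers $d(x_i,x_j)-r_i-r_j$ avoid a small interval. He then iterates over scales. We use the same selection to keep these numbers away from *each other*. The resulting weighted Voronoi cells are linked by isolated bridges, each involving only two cells, so the conductance of each bridge can be tuned separately.

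This corrects an energy at one scale with bounds that are no worse than those at the preceding, finer scale. Theorem 2 uses a simpler greedy separation in the same scheme.

Multiscale weights are familiar from work on conformal gauges [CP]. Condition (S) below is a form of the cutoff Sobolev inequality of Barlow and Bass. We also use De Giorgi iteration, Moser's logarithmic estimate, and limits of traces on finite sets in the manner of Kigami.

Apart from standard facts [FOT, He], we quote one result. See [GH, GHL], and [KM, Theorem 4.5] for the setting that includes bounded spaces.

**Theorem H.** Let $(X,\theta)$ be proper and connected, with a doubling measure $\mu$ (hence also reverse doubling), and let $\beta\ge2$. Suppose a strongly local regular Dirichlet form on $L^2(\mu)$ satisfies EHI and, for some $A_1,A_2>1$,
$$\operatorname{cap}\big(B_\theta(z,R),X\setminus B_\theta(z,A_1R)\big)\asymp \mu(B_\theta(z,R))R^{-\beta}\qquad(0<R<\operatorname{diam}_\theta X/A_2).$$
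Then HKE($\beta$) holds.

### Notation and products of weights

Write $B(E,r)$ for the open $r$-neighbourhood of $E$, and $\langle t\rangle=\min(1,\max(0,t))$. Fix $o\in X$. Put $r_n=\delta^n$ for $n\in\mathbb Z$, where $\delta$ will be small. Note that $X$ is proper.

Both constructions start from a constant weight $\sigma_N$ at a finest level $N\ge0$. They set $\sigma_n=\varphi_n\sigma_{n+1}$ for $n<N$, where
$$C^{-1}\le\varphi_n\le C,\qquad \operatorname{Lip}(\log\varphi_n)\le C/r_n,$$
with $C$ independent of $n$ and $N$. Define $w_n^N$ for all $n\le N$ by
$$w_0^N=\prod_{k<0}\frac{\varphi_k}{\varphi_k(o)},\qquad w^N_{n+1}=\varphi_nw^N_n.$$
Summing a geometric series gives
$$\operatorname{Lip}(\log w_n^N)\le C'/r_n,\qquad \sigma^N:=w_n^N\sigma_n\ \text{ is independent of }n. \tag{1}$$
Thus, on balls of radius comparable to $r_n$, the weight $\sigma^N$ is comparable to a constant multiple of $\sigma_n$. By Arzelà–Ascoli, along a subsequence $N\to\infty$, each $w_n^N$ converges locally uniformly to a positive function $w_n$.

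## 2. Proof of Theorem 2

Replace $d(x,y)$ by the infimum of the diameters of continua containing $x$ and $y$. This bi-Lipschitz change makes all open balls connected.

Fix $N$. A *chain* is a finite sequence with steps of length at most $r_N$. For a positive continuous function $\sigma$, a step from $z$ to $z'$ costs $\min(\sigma(z),\sigma(z'))\,d(z,z')$. Let $\rho_\sigma(x,y)$ be the infimal cost of a chain from $x$ to $y$. Call $\sigma$ *$n$-balanced* if, for all $x,y$,
$$d(x,y)\le r_n\ \Rightarrow\ \rho_\sigma(x,y)\le A,\qquad\text{and}\qquad d(x,y)\le5r_n(1+\rho_\sigma(x,y)).$$
For $A\ge1$, the constant $\sigma_N=1/r_N$ is $N$-balanced.

**Lemma 3.** There is $A$, depending only on the doubling constant, such that for every small $\delta$ there are $\varepsilon,C>0$ with the following property. If $n<N$ and $\sigma$ is $(n+1)$-balanced, then $\varphi\sigma$ is $n$-balanced for some $\varphi:X\to[\varepsilon,40\delta]$ with $\operatorname{Lip}(\log\varphi)\le C/r_n$.

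*Proof.* Rescale so that $r_n=1$. Put $\rho=\rho_\sigma$, $s=1/(10\delta)$ and $R=5(A+2)$. For small $\delta$,
$$\rho(x,y)\le s+A\ \Rightarrow\ d(x,y)\le1 .$$

A *$\delta$-path* is a finite sequence with steps of length at most $\delta$. In a shortest $\delta$-path between two points within a given set, the even-indexed points are $\delta$-separated. Doubling therefore bounds its number of steps in terms of the diameter of the set divided by $\delta$. Since balls are connected, there is $A'$, independent of $\delta$, such that $d\le(R+1)\delta$ implies $\rho\le A'$. Take $\delta$ so small that $s/8>A+A'$.

Let $V$ be a maximal $1$-separated set. Colour it with colours $1,\dots,M$ so that points of the same colour are more than $10$ apart. Here $M$ depends only on the doubling constant. By induction on the colour, define the *cores*
$$P_v=\{z\in B(v,1):\rho(z,P_{v'})\ge s\text{ for all $v'$ of smaller colour}\}.$$
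Distinct cores are at $\rho$-distance at least $s$. Every point is at $\rho$-distance less than $s$ from some core.

Let $\varphi=\varepsilon$ at $d$-distance at most $R\delta$ from $\bigcup P_v$, and $\varphi=4/s=40\delta$ at distance at least $(R+1)\delta$. In between, let $\log\varphi$ be linear in the distance. Put $\rho'=\rho_{\varphi\sigma}$, so that $\rho'\le4\rho/s$.

*Upper bound.* Two points at distance at most $\delta$ are joined by a chain of $\sigma$-cost at most $A+1$, and this chain stays within $R\delta$ of its starting point. So we can choose $\varepsilon=\varepsilon(\delta)$ such that every $\delta$-path component of a core has $\rho'$-diameter at most $1$.

If $P_v=B(v,1)$, it is a single such component and contains $v$. Otherwise every component has a point within $\delta$ of $B(v,1)\setminus P_v$. That point is at $\rho$-distance less than $s+A$ from a core of smaller colour. Descending through the colours, we attach to each $z\in X$ a point $v(z)\in V$ with
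$$\rho'(z,v(z))\le9M+4,\qquad d(z,v(z))\le3M+1.$$
If $d(x,y)\le1$, join $x$ to $y$ by a $\delta$-path $(z_i)$ in $B(x,2)$. Consecutive points $v(z_i)$ are at $\rho'$-distance at most $18M+9$. They take at most $M'$ values, where $M'$ depends only on the doubling constant. Erasing loops gives $\rho'(x,y)\le(M'+1)(18M+9)$. We define $A$ to be this number.

*Lower bound.* Let $d(x,y)>4$. At most one core is at $\rho$-distance less than $s/2$ from $x$. Let $E$ consist of $x$ and that core, if it exists. All other cores are at $\rho$-distance at least $s/2$ from $E$. Also $E\subset\overline B(x,3)$, so $\rho(y,E)\ge s$.

Let $g$ be $\rho(\cdot,E)$ truncated to $[s/8,3s/8]$. If $g$ changes along a step, both ends of the step are at $\rho$-distance at least $s/8-A>A'$ from all cores. Hence $\varphi=4/s$ at both ends. It follows that $\rho'(x,y)\ge(4/s)(g(y)-g(x))=1$.

Finally, cut an arbitrary chain each time it has moved a distance greater than $4$. Each completed piece has displacement at most $5$ and cost at least $1$. Thus $d\le5(1+\rho')$. ∎

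Choose $\delta$ with $40\delta\le\delta^\alpha$, iterate the lemma, and put $\rho^N=\rho_{\sigma^N}$. For $n+2\le N$, (1) gives
$$d(x,y)\le r_n\Rightarrow\rho^N(x,y)\le Cw_n^N(x),\qquad d(x,y)>r_{n+1}\Rightarrow\rho^N(x,y)\ge w_n^N(x)/C. \tag{2}$$
For the first bound, a chain from $x$ of $\sigma_n$-cost at most $A+1$ stays in $B(x,Cr_n)$. For the second, stop a chain when it first leaves $\overline B(x,10r_{n+2})$. This initial piece has $\sigma_{n+2}$-cost at least $1$.

We have $\varepsilon w^N_n\le w^N_{n+1}\le\delta^\alpha w_n^N$. By (2), a subsequence of $\rho^N$ therefore converges locally uniformly to a metric $\rho$ with
$$\rho(x,y)\asymp w_n(x)\qquad\text{when } r_{n+1}<d(x,y)\le r_n.$$
This gives quasisymmetry with $\eta(t)=C\max(t^\alpha,t^\gamma)$, where $\delta^\gamma=\varepsilon$.

Almost optimal chains from $x$ to $y$ stay in a fixed compact set, and the $\rho^N$-lengths of their steps tend to zero. They provide approximate midpoints, which subconverge to a $\rho$-midpoint. Since $\rho$ is complete, it is geodesic.

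The identity map to $(X,\rho)$ is locally $\alpha$-Hölder, which bounds the Hausdorff dimension. A $\rho$-ball about $x$ of radius comparable to $w_n(x)$ lies in $B(x,Cr_n)$. If $a$ exceeds the Assouad dimension of $d$, this set is covered by $C\delta^{-ak}$ $d$-balls of radius $r_{n+k}$. Each has $\rho$-diameter at most $C\delta^{\alpha k}w_n(x)$. This bounds the Assouad dimension. ∎

## 3. Separated radii and isolated bridges

From now on, $(X,d)$ is complete and geodesic, and $\mu$ is a doubling measure. A constant is *structural* if it depends only on the doubling constant of $\mu$.

Let $V$ be $1$-separated, with every point of $X$ at distance at most $1$ from $V$. Given radii $a_x\in[0,1/10]$, put
$$f_x=d(\cdot,x)-a_x,\qquad g(x,y)=d(x,y)-a_x-a_y\qquad(x,y\in V).$$
A pair $e=\{x,y\}$ of distinct points is a *bridge* if $g(x,y)\le3$ and
$$\max(g(x,v),g(y,v))\ge g(x,y)\quad\text{for all }v\in V\setminus e.$$
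This is a weighted version of Toussaint's relative neighbourhood graph.

**Lemma 4.** There are structural constants $c\in(0,1/10)$ and $J$, and a choice of radii, such that:

1. Points of $V$ at distance at most $3$ are joined by a sequence of at most $J$ bridges.
2. For each bridge $e=\{x,y\}$ there is a point $z_e$ on a geodesic from $x$ to $y$ with $f_x(z_e)=f_y(z_e)\le f_v(z_e)-c$ for all $v\in V\setminus e$.

*Proof.* Following Rajala, choose the radii one at a time. We require
$$|g(x,y)-g(x,v)|\ge c\quad\text{for distinct }x,y,v\text{ with }d(x,y),d(x,v)\le10. \tag{3}$$
This condition involves only $a_y-a_v$. When $a_y$ is chosen, the earlier choices exclude a structurally bounded number of intervals of length $2c$. For small $c$, these do not cover $[0,1/10]$.

Suppose $g(x,y)\le3$ and $\{x,y\}$ is not a bridge. By (3), some $v$ satisfies $g(x,v),g(v,y)\le g(x,y)-c$. Replace the pair by these two pairs and repeat. As $g$ is positive on distinct points, this proves the first assertion with $J=2^{\lceil3/c\rceil}$.

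For a bridge, choose $z_e$ on a geodesic with $f_x(z_e)=f_y(z_e)=g(x,y)/2$. Given $v\notin e$, we may assume $g(x,v)\ge g(x,y)$. Then $g(x,v)\ge g(x,y)+c$, by (3) or because $d(x,v)>10$. The second assertion follows from $g(x,v)\le f_x(z_e)+f_v(z_e)$. ∎

Put $s=c/100$ and $B_e=B(z_e,5s)$. For $e=\{x,y\}$, put $\Delta_e=f_y-f_x$, with either orientation. On $B_e$,
$$|\Delta_e|<10s,\qquad f_v-\max(f_x,f_y)>90s\quad(v\notin e). \tag{4}$$
In particular, the balls $B_e$ are pairwise disjoint.

## 4. Correcting an energy at one scale

Fix nested $r_n$-separated sets $V_n\ni o$, $n\in\mathbb Z$, with $\operatorname{dist}(\cdot,V_n)\le r_n$. To obtain them, take nested maximal separated sets starting at level $-k$, and pass to a subsequential limit as $k\to\infty$.

Let $Y_N$ be the metric graph with vertex set $V_N$ and an edge of length $d(x,y)$ whenever $0<d(x,y)\le3r_N$. It is connected and locally finite. Map each edge isometrically onto a geodesic in $X$. We identify sets and functions on $X$ with their pullbacks to $Y_N$.

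All functions $u$ on $Y_N$ are continuous and of class $H^1$ on each edge. For $x\in V_N$, $u(x)$ means the value at the vertex $x$. Given a positive continuous weight $\sigma$ on $X$, put $d\Gamma_u=\sigma|u'|^2\,dl$, where $dl$ is length measure.

Call $\sigma$ *$n$-good*, with constants $K,A,\Theta$, if the following hold for every $x\in V_n$.

**(R)** For all $u$ and all $y\in V_n$ with $d(x,y)\le3r_n$,
$$|u(x)-u(y)|^2\le A\,\Gamma_u(B(x,Kr_n)).$$

**(C)** There is $h_x:Y_N\to[0,1]$, equal to $1$ on $\overline B(x,r_n)$ and to $0$ off $B(x,10r_n)$, with $\Gamma_{h_x}(Y_N)\le A$.

**(S)** For all $u$, this function satisfies
$$\int(u-u(x))^2\,d\Gamma_{h_x}\le\Theta\,\Gamma_u(B(x,Kr_n)).$$

The constant weight $\sigma_N=r_N$ is $N$-good if $K\ge20$ and $A,\Theta$ exceed a structural constant. Indeed, take $h_x=\langle2-d(x,\cdot)/r_N\rangle$ and apply Cauchy–Schwarz along paths with boundedly many edges.

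### Two consequences of goodness

Suppose $\sigma$ is $m$-good, and let $\gamma$ be a curve in $X$ joining $x,y\in V_m$. Applying (R) to net points along $\gamma$ gives
$$|u(x)-u(y)|^2\le A\big(1+\operatorname{length}(\gamma)/r_m\big)^2\,\Gamma_u\big(B(\gamma,(K+1)r_m)\big). \tag{5}$$

For a $\lambda$-Lipschitz function $\xi:X\to[0,1]$, define
$$I_m\xi=\frac{\sum_{p\in V_m}\xi(p)h_p}{\sum_{p\in V_m}h_p},\qquad Z=\{p\in V_m:\xi\text{ is nonconstant on }B(p,20r_m)\}.$$
The denominator is at least $1$. We have $I_m\xi=\xi$ at any point where $\xi$ is constant on the surrounding ball of radius $10r_m$. Moreover,
$$|(I_m\xi)'|=\Big|\frac{\sum_p(\xi(p)-I_m\xi)h_p'}{\sum_ph_p}\Big|\le20\lambda r_m\sum_{p\in Z}|h_p'|.$$
If $\operatorname{Lip}(\log\omega)\le C_0/r_m$, then (C), (S) and bounded overlap yield
$$\int\omega u^2\,d\Gamma_{I_m\xi}\le C(\lambda r_m)^2\Big[\Theta\int_{B(Z,Kr_m)}\omega\,d\Gamma_u+\sum_{p\in Z}\omega(p)u(p)^2\Big]. \tag{6}$$
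Here $C$ depends only on $C_0,K,A$ and the doubling constant. If the left integral is restricted to a set $U$, we may replace $Z$ by $Z\cap B(U,10r_m)$.

### The correction

Define
$$\mu_n(z)=\int(2-d(z,y)/r_n)_+\,d\mu(y),\qquad b_n=\frac{\mu_{n+1}}{\delta\mu_n}.$$
By doubling, $\mu_n(z)\asymp\mu(B(z,r_n))$ and $\operatorname{Lip}(\log\mu_n)\le C/r_n$, with structural constants.

**Proposition 5.** There are structural constants $K,A,\Theta,\delta,C_*$ with the following property. If $n<N$ and $\sigma$ is $(n+1)$-good, then $\varphi\sigma$ is $n$-good, with the same constants, for some $\varphi$ satisfying
$$b_n\le\varphi\le C_*,\qquad\operatorname{Lip}(\log\varphi)\le C_*/r_n,\qquad\varphi\ge2\text{ on }V_n.$$

*Proof.* Rescale so that $r_n=1$, and apply Section 3 to $V=V_n$. Write $b=b_n$, $I=I_{n+1}$ and $\ell=\delta^{1/4}$. Throughout the proof, $\Gamma$ refers to $\sigma$.

*Order of the constants.* Let $M$ be a structural bound for the number of bridges with an endpoint in a given ball of radius $5$. Fix $K=4J+20$, and fix $A\ge\max(5J^2,3M+1)$ large enough for the initial weight. Below, $C$ and $q$ denote structural constants **independent of $\delta$, $\Theta$ and a further parameter $\Lambda$**. They may change from line to line. We take $\Theta$ to be a fixed power of $1/\delta$, determined in Step 5. We take $\Lambda$ to be a larger fixed power, determined in Step 3. Finally we take $\delta$ small.

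Doubling gives
$$\delta^q\le b\le\delta^{-1},\qquad\operatorname{Lip}(\log b)\le C/\delta,\qquad\sum_{p\in V_{n+1}\cap B(z,20)}b(p)\le C/\delta.$$
Hence (6), with $u=1$, shows that for $\lambda$-Lipschitz $\xi$,
$$\int_{B(z,10)}b\,d\Gamma_{I\xi}\le C\lambda^2\delta. \tag{7}$$

**Step 1: the conductance of a bridge.** For $0\le\tau\le s$, let $U_e(\tau)=B(z_e,2s+\tau)$. Let $\kappa_e(\tau)$ be the infimum of $\int_{U_e(\tau)}b\,d\Gamma_u$ over functions which, within $U_e(\tau)$, satisfy
$$u=1\text{ where }\Delta_e\ge2s-\tau,\qquad u=0\text{ where }\Delta_e\le-(2s-\tau).$$
This quantity is nondecreasing in $\tau$. Testing with $I\langle\frac12+\Delta_e/s\rangle$ gives $\kappa_e(s)\le C\delta$.

On the geodesic through $z_e$, the two points at distance $3s/2$ from $z_e$ have $\Delta_e=\pm3s$. Apply (5) along this segment, extended to nearest points of $V_{n+1}$. This gives $\kappa_e(0)\ge\delta^q$.

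As $\delta\to0$, the number $2^{\lfloor s/(5\ell)\rfloor}$ grows faster than any power of $1/\delta$. So there is $\tau_e\in[0,s-5\ell]$ with
$$\kappa_e(\tau_e+5\ell)\le2\kappa_e(\tau_e). \tag{8}$$
Put
$$t_e=1/\kappa_e(\tau_e),\qquad\eta_e=2s-\tau_e,\qquad U_e^j=U_e(\tau_e+j\ell)\quad(0\le j\le5).$$
Then $1\le(C\delta)^{-1}\le t_e\le\delta^{-q}$ and $U_e^5\subset B(z_e,3s)$.

**Step 2: the weight.** For each bridge $e=\{x,y\}$ and each of its endpoints $x$, let
$$H_{e,x}=\{f_y-f_x\ge\eta_e-2\ell\}\cap\bigcap_{v\in V\setminus e}\{f_v-f_x\ge50s\}.$$
This set lies in $B(x,2)$. Let $H$ be the union of $V$ and all the sets $H_{e,x}$, and let $H^+=B(H,\ell)$.

Let $D(z)$ be the difference between the two smallest of the numbers $f_v(z)$. It is $2$-Lipschitz. (If $V$ is a singleton, put $D=\infty$.) We claim that
$$D>s/2\text{ on }H^+,\qquad|\Delta_e|\ge\eta_e-4\ell\text{ on }H^+\cap U_e^5. \tag{9}$$
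The first assertion follows from $D\ge s-2\ell$ on $H$. For the second, (4) shows that $B_e$ misses $V$, and that it meets $H_{e',v}$ only if $e'=e$.

Define
$$\varphi=b\cdot\max\Big\{1,\ \sup_e t_e\exp\big(-\operatorname{dist}(\cdot,U_e^0)/\delta\big),\ \Lambda\exp\big(-\operatorname{dist}(\cdot,H)/\delta\big)\Big\}.$$
Then $\operatorname{Lip}(\log\varphi)\le C/\delta$. Also $\varphi\ge t_eb$ on $U^0_e$, and $\varphi\ge\Lambda b\ge2$ on $H$. Since $\exp(-\ell/\delta)$ is smaller than any fixed power of $\delta$, the following hold **outside $H^+$**:
$$\varphi\le t_eb\text{ on }B_e,\qquad\varphi=b\text{ off }\bigcup_eU_e^1,\qquad\varphi\le\delta^{-q}. \tag{10}$$

**Step 3: property (R).** Fix a bridge $e=\{x,y\}$, and put
$$\chi_x=I\langle2(\Delta_e-\eta_e+\ell)/\ell\rangle,\qquad\chi_y=I\langle2(-\Delta_e-\eta_e+\ell)/\ell\rangle.$$
The function $u-\sum_{v\in e}\chi_v(u-u(v))$ equals $u(x)$ where $\Delta_e\ge\eta_e$, and equals $u(y)$ where $\Delta_e\le-\eta_e$. By the definition of $t_e$,
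$$|u(x)-u(y)|^2\le3t_e\int_{U_e^0}b\,d\Gamma_u+3t_e\sum_{v\in e}\int_{U_e^0}b\,(u-u(v))^2\,d\Gamma_{\chi_v}.$$

Apply (6) to the term with $v=x$. Each relevant net point $p$ lies in $B_e$ and satisfies $\Delta_e(p)\ge\eta_e-\ell-40\delta$. Along a geodesic from $p$ to $x$, every difference $f_{v'}-f_x$ is nondecreasing. By (4), the $(K+1)\delta$-neighbourhood of this geodesic therefore lies in $H_{e,x}$.

So (5) and (6) bound this term, including its factor $3t_e$, by $\Theta\delta^{-q}\Gamma_u(H_{e,x})$. Choose $\Lambda$ so that $\Lambda b\ge\Theta\delta^{-q}$. Treating $y$ in the same way, we obtain
$$|u(x)-u(y)|^2\le5\int_{B(x,6)}\varphi\,d\Gamma_u.$$
The first assertion of Lemma 4 now gives (R) for $\varphi\sigma$.

**Step 4: property (C).** Fix $x\in V$, and put
$$S=V\cap B(x,5),\qquad G=\min_{v\in V\setminus S}f_v-\min_{v\in S}f_v,\qquad\chi=I\langle\tfrac12+4G/s\rangle.$$
If $S=V$, read $G=\infty$ and $\chi=1$. We have $|G|\ge D$ everywhere, $G\ge1$ on $B(x,2)$, and $G\le-1$ off $B(x,8)$. Also $\chi=1$ where $G\ge s/4$, and $\chi=0$ where $G\le-s/4$.

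Call a bridge *crossing* if exactly one of its endpoints lies in $S$. There are at most $M$ crossing bridges. By (4), we can orient each so that $\Delta_e=G$ on $B_e$. In particular, $B_e\subset B(x,8)\setminus B(x,2)$. For every other bridge, $\chi$ is constant on $B_e$.

For a crossing bridge, (8) provides a competitor $u_e$ for $\kappa_e(\tau_e+5\ell)$ with
$$0\le u_e\le1,\qquad\int_{U_e^5}b\,d\Gamma_{u_e}\le3/t_e.$$
Apply $I$ to a $1/\ell$-Lipschitz function equal to $1$ on $U_e^2$ and to $0$ off $U_e^3$. This gives $\zeta_e$, equal to $1$ on $U_e^1$ and to $0$ off $U_e^4$. Put
$$\psi=\chi+\sum_{e\text{ crossing}}\zeta_e(u_e-\chi).$$
We estimate $\int\varphi\,d\Gamma_\psi$ region by region.

- On $H^+$, (9) gives $\psi=\chi\in\{0,1\}$. This set contributes nothing.
- For a noncrossing bridge, $B_e$ contributes nothing.
- For a crossing bridge, $U_e^1\setminus H^+$ contributes at most $3$, by (10).
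- On the remainder, $\varphi=b$. By (7) and $1/t_e\le C\delta$, the contribution is at most $C(\delta+\delta/\ell^2)\le1$.

The total is at most $3M+1\le A$. Let $h$ minimize $\int\varphi\,d\Gamma_h$ among functions equal to $1$ on $\overline B(x,1)$ and to $0$ off $B(x,10)$. Then $0\le h\le1$. Since $\psi$ is a competitor, $h$ satisfies (C).

**Step 5: property (S).** Put $v=u-u(x)$. The set $Z$ associated with $\chi$ lies in $B(x,8)\cap\{|G|<s/4\}$, so it misses $H^+$ by (9). Thus $\varphi\le\delta^{-q}$ on $Z$, independently of $\Lambda$. Using (5), (6) and $\varphi\ge\delta^q$, we get
$$\int\varphi v^2\,d\Gamma_\chi\le(C\delta^2\Theta+\delta^{-q})\int_{B(x,10)}\varphi\,d\Gamma_u.$$
The function $v^2(h-\chi)$ is an admissible variation of $h$. Therefore
$$\int\varphi\sigma\,h'\,\big[v^2(h'-\chi')+2vv'(h-\chi)\big]\,dl=0.$$
Since $|h-\chi|\le\mathbf 1_{B(x,10)}$, Cauchy–Schwarz gives
$$\int\varphi v^2\,d\Gamma_h\le2\int\varphi v^2\,d\Gamma_\chi+8\int_{B(x,10)}\varphi\,d\Gamma_u.$$
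So (S) holds with constant $2C\delta^2\Theta+2\delta^{-q}+8$. For $\Theta=\delta^{-q-1}$ and small $\delta$, this is at most $\Theta$. ∎

## 5. A uniform Harnack inequality on the graphs

From now on $\delta$ and $\Theta$ are fixed. Constants may depend on them, but not on $N$. Iterate Proposition 5, form $\sigma^N$ as in (1), and put
$$E^N(u;U)=\int_U\sigma^N|u'|^2\,dl,\qquad E^N(u)=E^N(u;Y_N).$$
By (1), estimate (6) applies at every level $m\le N$ with $\omega=w_m^N$. Similarly, (5) bounds $w^N_m(x)|u(x)-u(y)|^2$ by a constant times the local $E^N$-energy when $\gamma$ has length $O(r_m)$.

Harmonicity in this section refers to $E^N$. A function is subharmonic if its energy pairing with nonnegative test functions is nonpositive.

**Proposition 6.** Put $L=2000K$. There is $c_0\in(0,1)$ with the following property. Let $x\in V_n$ with $n\le N$, and let $u\ge0$ be superharmonic on $B(x,Lr_n)$. Then $u\ge c_0u(x)$ on $B(x,2r_n)$. If $u$ is harmonic, then also $u\le u(x)/c_0$ there.

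*Proof.* By adding a small constant, we may assume $u>0$. Normalize $r_n=1$ and $w_n^N(x)=1$. Write $B_t=B(x,t)$ and $V^j=V_{n+j}$ for $0\le j\le N-n$. By the maximum principle on each edge, it suffices to prove the bounds at the vertices in $B_5$.

On $B_L$ we have $C^{-j-1}\le w^N_{n+j}\le C^{j+1}$, and $V^j\cap B_L$ has at most $C^{j+1}$ points. Put $\alpha_j=100K\,2^{-j}$. Apply $I_{n+j}$ to a radial cutoff that decreases linearly across the middle third of $B_{t+\alpha_j}\setminus B_t$, and call the result $\chi$.

If $v\ge0$ is subharmonic on $B_{t+\alpha_j}$, where $t+\alpha_j\le L$, then testing with $\chi^2v$ and using (6) gives
$$E^N(v;B_t)\le C4^{-j}E^N(v;B_{t+\alpha_j})+C^{j+1}\max_{V^j\cap B_{t+\alpha_j}}v^2. \tag{11}$$
Here we used $\delta\le1/4$.

*A supremum bound.* We claim that every subharmonic $v$ on $B_{400K}$ satisfies
$$\max_{V_N\cap B_5}v\le v(x)+C\,E^N(v;B_{400K})^{1/2}. \tag{12}$$
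Put $t_0=300K$ and $t_{j+1}=t_j-\alpha_j$, so that $t_j\ge100K$. Define
$$\lambda_j=\max_{i\le j}\ \max_{V^i\cap B_{t_i}}v,\qquad e_j=E^N((v-\lambda_j)_+;B_{t_j}).$$
The function $(v-\lambda_j)_+$ vanishes on $V^j\cap B_{t_j}$. Hence (11) gives $e_{j+1}\le C4^{-j}e_j$, and so $e_j\le C^j2^{-j(j-1)}e_0$.

Join each point of $V^{j+1}\cap B_{t_{j+1}}$ to a nearest point of $V^j$. By (5), $(\lambda_{j+1}-\lambda_j)^2\le C^{j+1}e_j$. These increments sum to at most $Ce_0^{1/2}$. Finally, (5) bounds $\lambda_0-v(x)$ by $CE^N(v;B_{400K})^{1/2}$. This proves (12).

*The lower bound.* Take the cutoff $\chi$ with $j=0$ and $t=400K$. Testing the superharmonicity of $u$ with $\chi^2/u$ gives
$$E^N(\log u;B_{400K})\le4E^N(\chi)\le C. \tag{13}$$
Now apply (12) to the subharmonic function $-\log u$.

*The upper bound.* Let $u$ be harmonic with $u(x)=1$. Estimate (13) used only the ball $B_{500K}$. It therefore holds, after rescaling, at level $n+j$ around every $y\in V^j\cap B_{700K}$. By (5), $\log u$ changes by at most $C$ from such a $y$ to any point of $V^j$ or $V^{j+1}$ within distance $3\delta^j$ (the latter when $j<N-n$). Passing successively to nearest points in coarser nets, we obtain
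$$u\le C^{j+1}\quad\text{on }V^j\cap B_{600K}.$$

Now put $t_0=400K$, $t_{j+1}=t_j+\alpha_j$ and $e_j=E^N(u;B_{t_j})$. By (11),
$$e_j\le C4^{-j}e_{j+1}+C^{j+1}.$$
At the last level $j=N-n$ we have $e_j\le C^{j+1}$, because $u$ minimizes energy on each edge. Iterating gives $e_0\le\sum_jC^{2j+1}2^{-j(j-1)}\le C'$. Apply (12) to $u$. ∎

We record two consequences of the lower bound. If $u$ is harmonic on $B(x,Lr_n)$, then
$$\operatorname*{osc}_{B(x,2r_n)}u\le(1-c_0)\operatorname*{osc}_{B(x,Lr_n)}u. \tag{14}$$
If $v\ge0$ is subharmonic there and $v(x)=0$, then
$$\sup_{B(x,2r_n)}v\le(1-c_0)\sup_{B(x,Lr_n)}v. \tag{15}$$

## 6. The limiting Dirichlet form

### 6.1. The energy

Let $V_*=\bigcup_n V_n$, and choose finite sets $W_k\uparrow V_*$. For $u:V_*\to\mathbb R$ and large $N$, put
$$T_k^N(u)=\min\{E^N(v):v=u\text{ on }W_k\}.$$
The minimizer $u_k^N$ is harmonic away from the vertices in $W_k$. Its values lie between $\min_{W_k}u$ and $\max_{W_k}u$.

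For fixed $k$, the quadratic forms $T_k^N$ are bounded in $N$, as one sees by testing with the functions $h_x$ at a sufficiently fine fixed level. Pass to a subsequence along which $T_k^N\to T_k$ for all $k$, and $w_n^N\to w_n$ for all $n$. The forms $T_k$ increase with $k$. Define
$$\mathcal E(u)=\sup_kT_k(u),\qquad\mathcal H=\{u:V_*\to\mathbb R:\mathcal E(u)<\infty\}.$$

The following properties pass directly from the finite-dimensional forms.

- $\mathcal E$ is quadratic and lower semicontinuous under pointwise convergence.
- Composition with a $1$-Lipschitz function does not increase $\mathcal E$.
- $\mathcal E(uv)^{1/2}\le\|u\|_\infty\mathcal E(v)^{1/2}+\|v\|_\infty\mathcal E(u)^{1/2}$.
- If functions $v^N$ on $Y_N$ converge pointwise on $V_*$ to $v$ along a subsequence, then $\mathcal E(v)\le\liminf E^N(v^N)$ along that subsequence.

Summing (R), and passing to the limit in finite partial sums, gives
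$$\sum_{\substack{x,y\in V_n\\ d(x,y)\le3r_n}}w_n(x)|u(x)-u(y)|^2\le C\mathcal E(u). \tag{16}$$
With lower semicontinuity, this shows that $\mathcal H$ modulo constants is a Hilbert space. It also shows that pointwise convergent sequences of bounded energy converge weakly.

### 6.2. Continuous functions

Let $\mathcal C=\{u\in C_c(X):u|_{V_*}\in\mathcal H\}$. Given $u:V_*\to\mathbb R$, let $u_k$ be a pointwise subsequential limit of $u_k^N$ on $V_*$. Then $u_k=u$ on $W_k$, and $\mathcal E(u_k)\le T_k(u)<\infty$.

**Lemma 7.** Each $u_k$ extends continuously to $X$. If $u$ is bounded and continuous on $X$, then $u_k\to u$ locally uniformly. Every $u\in C_c(X)$ is a uniform limit of functions in $\mathcal C$ supported in $\operatorname{supp}u$.

*Proof.* Near $z\notin W_k$, iterate (14), using the net points nearest to $z$. Near $z\in W_k$, iterate (15) for the subharmonic function $|u_k^N-u(z)|$. In both cases, the oscillation of $u_k$ on $V_*\cap B(z,r)$ tends to zero with $r$. This gives the extension.

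Suppose $|u-u(z)|\le\varepsilon$ on $B(z,r)$. Fix a large $m$, and take $k$ so large that $W_k\supset V_m\cap B(z,r)$. The function $(|u_k^N-u(z)|-\varepsilon)_+$ is subharmonic on $B(z,r)$ and vanishes on $V_m\cap B(z,r)$. By (15), its supremum decreases by the factor $1-c_0$ whenever the radius is reduced by $(L+1)r_m$. For large $m$, it is therefore at most $\varepsilon$ on $B(z,r/2)$. This proves locally uniform convergence.

Finally, let $u\in C_c(X)$, and choose $n$ with $\operatorname{supp}u\subset B(o,r_n/2)$. Let $h\in\mathcal H$ be a pointwise subsequential limit of the level-$n$ functions $h_o$. Choose $k$ with $|u_k-u|\le\varepsilon$ on $B(o,10r_n)$. Then
$$h\cdot\operatorname{sgn}(u_k)(|u_k|-\varepsilon)_+$$
defines an element of $\mathcal C$. It is supported in $\operatorname{supp}u$ and lies within $2\varepsilon$ of $u$. ∎

By truncation, $\mathcal C$ contains a cutoff function for every compact subset of an open set.

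**Lemma 8.** If $u,v\in\mathcal C$ and $v$ is constant near $\operatorname{supp}u$, then $\mathcal E(u,v)=0$.

*Proof.* Put $\Sigma=\operatorname{supp}u$, and suppose $v=a$ on $B(\Sigma,5r)$. Define
$$\chi_1=I_m\langle2-\operatorname{dist}(\cdot,\Sigma)/r\rangle,\qquad\chi_2=I_m\langle\operatorname{dist}(\cdot,\Sigma)/r-3\rangle.$$
For large $m$ these functions have disjoint supports. Take $W_k\supset V_m\cap B(\Sigma,5r)$. The functions
$$\chi_1u_k^N\pm\big(a+\chi_2(v_k^N-a)\big)$$
agree with $u\pm v$ on $W_k$. Moreover, $u_k^N$ and $v_k^N-a$ vanish on the respective sets $Z$ in (6). Hence
$$T_k^N(u\pm v)\le(1+Cr_m/r)^2\big(T_k^N(u)+T_k^N(v)\big).$$
Let $N$, then $k$, then $m$ tend to infinity. We get $\mathcal E(u\pm v)\le\mathcal E(u)+\mathcal E(v)$ for both signs. ∎

### 6.3. Closability in $L^2(\mu)$

Put $\Psi_n=\mu_n/w_n$. Proposition 5 and (1) give
$$C^{-1}\Psi_n\le\Psi_{n+1}\le\delta\Psi_n,\qquad\operatorname{Lip}(\log\Psi_n)\le C/r_n. \tag{17}$$
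Since $\varphi_n\ge2$ on $V_n$, we also have $w_n(x)\to\infty$ for every $x\in V_*$.

Let $\pi_m:X\to V_m$ be a Borel nearest-point map. The points $\pi_m(z)$ and $\pi_{m+1}(z)$ are joined by boundedly many steps in $V_{m+1}$, each of length at most $3r_{m+1}$. The fibre of $\pi_{m+1}$ over $y$ has measure at most $C\mu_{m+1}(y)$. So (16) gives, for every ball $B$,
$$\int_B|u\circ\pi_{m+1}-u\circ\pi_m|^2\,d\mu\le C\,\mathcal E(u)\sup_B\Psi_m.$$

By (17), for every $u\in\mathcal H$ the functions $u\circ\pi_m$ converge in $L^2_{\rm loc}(\mu)$ to a function $\iota u$. For continuous $u$ we have $\iota u=u$. Summing over $m\ge n$ gives, for $x\in V_n$,
$$\frac1{\mu(B(x,r_n/2))}\int_{B(x,r_n/2)}|\iota u-u(x)|^2\,d\mu\le\frac{C\mathcal E(u)}{w_n(x)}. \tag{18}$$
Thus $u(x)$ is the limit of the averages of $\iota u$ around $x$. In particular, $\iota$ is injective.

Consider a sequence in $\mathcal C$ that is Cauchy for $\mathcal E+\|\cdot\|_2^2$. By (18) it converges pointwise on $V_*$ to some $u$, and by lower semicontinuity it converges to $u$ in energy. Applying (18) on large balls about $o$ identifies its $L^2$ limit with $\iota u$. Since $\iota$ is injective, $(\mathcal E,\mathcal C)$ is closable.

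Let $(\mathcal E,\mathcal F)$ be the closure, and identify $u$ with $\iota u$. The Markov property passes to the closure [FOT, §3.1], and Lemma 7 gives regularity. By (18), $\mathcal F\cap C_c(X)=\mathcal C$. Lemma 8 shows that the jump and killing measures in the Beurling–Deny formula vanish. So $(\mathcal E,\mathcal F)$ is a strongly local regular Dirichlet form.

We need one more approximation fact.

**(A)** *If $f\in\mathcal H$ is bounded and vanishes outside a compact subset of an open set $O$, then $f$ is a weak limit in $\mathcal F$ of functions in $\mathcal C$ supported in $O$.*

Indeed, let $\chi\in\mathcal C$ be a cutoff for that compact set in $O$. The functions $\chi f_k$ are bounded in $\mathcal F$ and converge to $f$ on $V_*$. Evaluation at each point of $V_*$ is continuous on $\mathcal F$ by (18), which identifies every weak limit point with $f$.

### 6.4. The elliptic Harnack inequality

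A nonnegative harmonic function on $B(z,R)$ agrees on $B(z,R/2)$ with some nonnegative $u\in\mathcal F$. Put $B'=B(z,R/4)$. By (A) and truncation, $\mathcal E(u,f)=0$ for every $f\in\mathcal H$ vanishing off $B'$.

If $V_*\subset B'$, then $u$ is constant. Otherwise $u$ is the unique minimizer of $\mathcal E$ with its values on $V_*\setminus B'$.

Minimize $E^N$ with the values of $u$ prescribed only on $W_k\setminus B'$. The minimizers are nonnegative, are harmonic on $B'$, and have energy at most $T_k^N(u)$. Take pointwise subsequential limits, first in $N$ and then in $k$. The second limit exists by (16). The result agrees with $u$ off $B'$ and has energy at most $\mathcal E(u)$, so it equals $u$.

Let $n$ be the least integer with $(L+1)r_n\le R/4$. Apply Proposition 6 at a point of $V_n$ nearest to $z$, and pass to the limit. We obtain
$$u(y)\le c_0^{-2}u(y')\qquad\text{for all }y,y'\in V_*\cap B(z,r_n).$$
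Since $u=\lim u\circ\pi_m$ in $L^2_{\rm loc}$ and $r_n\asymp R$, EHI follows.

### 6.5. Heat kernel estimates

For $r_{n+1}<d(x,y)\le r_n$, put $Q(x,y)=\Psi_n(x)+\Psi_n(y)$, and put $Q(x,x)=0$. By (17), $Q$ is a quasi-metric. Every sufficiently small power of a quasi-metric is comparable to a metric [He, Proposition 14.5]. So there are $\beta\ge2$ and a metric $\theta$ with $\theta^\beta\asymp Q$.

By (17), $\theta$ is quasisymmetric to $d$. Given $z$ and $R$, choose $n$ with $\Psi_n(z)\asymp R^\beta$. Then
$$B(z,r_n/C)\subset B_\theta(z,R)\subset B(z,Cr_n),\qquad\mu(B_\theta(z,R))R^{-\beta}\asymp w_n(z).$$
It remains to compare the capacity in Theorem H with $w_n(z)$.

*Upper bound.* Apply $I_n$ to a $1/r_n$-Lipschitz radial cutoff equal to $1$ on $B(z,(C+20)r_n)$ and to $0$ off $B(z,(C+21)r_n)$. Take a pointwise subsequential limit in $N$. By (6) and (A), the limit lies in $\mathcal F$ and has energy at most $C'w_n(z)$. It is admissible for the capacity if $A_1$ is a sufficiently large constant.

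*Lower bound.* Let $R<\operatorname{diam}_\theta X/A_2$, with $A_2$ large. By connectedness and (17), the complement of $B_\theta(z,A_1R)$ contains a $d$-ball of radius comparable to $r_n$ at distance $O(r_n)$ from $z$. By (18), every admissible function therefore takes the values $1$ and $0$ at two points of $V_m\cap B(z,C'r_n)$, for some $m$ with $|m-n|\le C'$. Applying (16) along a bounded chain of net points shows that its energy is at least $w_n(z)/C''$.

Theorem H now gives HKE($\beta$).

## 7. Proof of Theorem 1

Theorem 2 gives (a)⇒(b). Sections 3–6, applied in the geodesic metric, give (b)⇒(d). Every complete doubling space carries a doubling measure [He, Theorem 13.3], so (d)⇒(c).

The implication (c)⇒(a) is essentially known [BCM], and we include a short proof. Let $\varepsilon$ be the constant in EHI. Given $x\ne y$, put $R=2d(x,y)/\varepsilon$. Suppose $x$ and $y$ lie in different components of the compact set $\overline B(x,R)$. Then some relatively clopen subset contains $x$ but not $y$. Its indicator is locally constant on $B(x,R)$, and hence harmonic there by regularity and strong locality. This contradicts EHI. So $x$ and $y$ lie in a continuum of diameter at most $4d(x,y)/\varepsilon$. ∎
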